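\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Main Question}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\e}{\mathbf{e}}

\title{Bilinear forms with Gauss sums beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain a power saving in bilinear forms with Gauss sums $g(\chi\psi)$ or Jacobi sums $J(\chi,\psi)$, where $\chi$ and $\psi$ run over arbitrary sets of about $q^{1/2}$ multiplicative characters of $\F_q$. This is the size at which the classical estimates become trivial, and we show that a saving is possible exactly when $q$ is not a square. Modulo a prime $p$ there is cancellation for all sets of size $p^{7/15+\epsilon}$, and any $p^{9/17-\epsilon}$ Dirichlet characters are almost orthogonal on every interval of length $p^{1-o(1)}$.
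\end{abstract}
\maketitle

\section{Introduction}

This paper is about cancellation in bilinear forms whose kernel is a Gauss sum, when nothing is known about the two sets of characters except their sizes. Let $\e$ be a non-trivial additive character of the finite field $\F_q$, and for multiplicative characters $\chi,\psi$ put
\[
g(\chi):=\sum_{x\ne0}\chi(x)\e(x),\qquad J(\chi,\psi):=\sum_{x\ne0,1}\chi(x)\psi(1-x).
\]
Over a prime field we prove the following bound.

\begin{theorem}[Bilinear forms with Gauss sums]\label{thm:main}
Let $p$ be a prime, and let $A,B$ be sets of multiplicative characters of $\F_p$ with $|B|\le|A|$. Then for all complex numbers $\alpha_\chi,\beta_\psi$ we have
\[
\sum_{\chi\in A}\sum_{\psi\in B}\alpha_\chi\beta_\psi\, g(\chi\psi)\ll p^{23/32}|A|^{9/32}|B|^{1/4}(\log p)\,\|\alpha\|_2\|\beta\|_2 .
\]
\end{theorem}

The estimate to beat is
\begin{equation}\label{eq:classical}
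\Bigl|\sum_{\chi\in A}\sum_{\psi\in B}\alpha_\chi\beta_\psi\, g(\chi\psi)\Bigr|\le \min\bigl(q,\,(q|A||B|)^{1/2}\bigr)\|\alpha\|_2\|\beta\|_2,
\end{equation}
in which the first term comes from orthogonality of characters and the second from $|g(\chi)|\le q^{1/2}$. For two sets of the same size $k$, Theorem \ref{thm:main} saves a power of $p$ over both terms when $p^{7/15+\epsilon}\le k\le p^{9/17-\epsilon}$. The two terms agree at $k=p^{1/2}$, and there the factor $p$ is reduced to $p^{63/64}\log p$. For bounded coefficients we get the following statement.

\begin{corollary}[Cancellation below the square root]\label{cor:cancel}
Let $\epsilon>0$, and let $A,B$ be sets of non-trivial characters modulo a prime $p$ with $|A|,|B|\ge p^{7/15+\epsilon}$. If $|\alpha_\chi|,|\beta_\psi|\le1$, then
\[
\Bigl|\sum_{\chi\in A}\sum_{\psi\in B}\alpha_\chi\beta_\psi\, g(\chi\psi)\Bigr|+\Bigl|\sum_{\chi\in A}\sum_{\psi\in B}\alpha_\chi\beta_\psi\, J(\chi,\psi)\Bigr|\ll_\epsilon p^{1/2-\epsilon/3}|A||B|.
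\]
\end{corollary}

The earlier results for arbitrary sets, due to Lu, Zheng and Zheng \cite{LZZ}, Xi \cite{Xi} and Lu and Zheng \cite{LZ}, all require one of the sets to be larger than $p^{1/2}$. In Proposition \ref{prop:refined} we use a recent incidence theorem of Lewko \cite{Le} to lower the exponent $7/15$ to $6/13$.

Over a general finite field there is an obstruction coming from a subfield of index two. The next theorem shows that \eqref{eq:classical} can be improved in every field which has no such subfield.

\begin{theorem}[Arbitrary finite fields]\label{thm:general}
Let $\delta=1/15000$. If $q$ is not a square, and $A,B$ are sets of at most $q^{1/2+\delta}$ multiplicative characters of $\F_q$, then
\[
\sum_{\chi\in A}\sum_{\psi\in B}\alpha_\chi\beta_\psi\, g(\chi\psi)\ll q^{1-\delta}\|\alpha\|_2\|\beta\|_2 .
\]
If $q$ is a square, then there are sets $A,B$ of size $q^{1/2}+1$ and coefficients of modulus $1$ for which this sum equals $(q-1)\|\alpha\|_2\|\beta\|_2$.
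\end{theorem}

These theorems say that characters from a sparse set stay almost orthogonal when they are restricted to a large set with additive structure. We give two examples.

\begin{corollary}[Characters on an interval]\label{cor:interval}
Let $A$ be a set of Dirichlet characters modulo a prime $p$, and let $I\subseteq[1,p-1]$ consist of $N$ consecutive integers. Then
\[
\sum_{x\in I}\Bigl|\sum_{\chi\in A}\alpha_\chi\chi(x)\Bigr|^2=\Bigl(N+O\bigl(p^{23/32}|A|^{17/32}(\log p)^2\bigr)\Bigr)\|\alpha\|_2^2 .
\]
\end{corollary}

The P\'olya--Vinogradov inequality gives the error term $O(|A|p^{1/2}\log p)$, which exceeds the main term for every $N$ once $|A|\ge p^{1/2}$. By duality, Corollary \ref{cor:interval} is also a large values estimate for sums $\sum_{x\in I}b_x\chi(x)$ in terms of $\|b\|_2$ alone. The Hal\'asz--Montgomery bound was improved in the corresponding range for Dirichlet polynomials with bounded coefficients by Guth and Maynard \cite{GM}; see \cite{CGL} for a version with characters.

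For the second example let $q=p^d$ with $p$ prime and $d\ge3$. The classes of trace zero form the Singer difference set $\cD$ in the cyclic group $\Gamma=\F_q^\times/\F_p^\times$. The characters of $\Gamma$, restricted to $\cD$, form an equiangular tight frame \cite{XZG}.

\begin{corollary}[Singer difference sets]\label{cor:singer}
Let $\delta=1/15000$, and let $d>2/\delta$ be odd. For every set $A$ of at most $q^{1/2+\delta}$ characters of $\Gamma$ we have
\[
\frac1{|\cD|}\sum_{x\in\cD}\Bigl|\sum_{\chi\in A}\alpha_\chi\chi(x)\Bigr|^2=\bigl(1+O(q^{-\delta/2})\bigr)\|\alpha\|_2^2 .
\]
When $d$ is even, the left hand side can exceed $p\|\alpha\|_2^2$ with $|A|=q^{1/2}+1$.
\end{corollary}

Thus for large odd $d$ the Singer frame has the restricted isometry property of order $|\cD|^{1/2+\delta}$. The first explicit matrices to pass the exponent $1/2$ were constructed for the purpose by Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite{BDFKK}. Equiangular tight frames were proposed as candidates in \cite{BFMW}, and those arising from McFarland difference sets are known to fail \cite{JMF}.

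\subsection{Background}

Katz and Zheng \cite{KZ} proved that the arguments of the Jacobi sums $J(\chi,\psi)$ equidistribute as $\chi$ and $\psi$ run over all characters. Shparlinski \cite{Sh2} asked what happens if the characters are confined to arbitrary subsets. Unless $\chi$ and $\psi$ are both trivial, we have
\begin{equation}\label{eq:JG}
J(\chi,\psi)=q^{-1}g(\chi)g(\psi)\overline{g(\chi\psi)},
\end{equation}
so with arbitrary coefficients there is no difference between Jacobi sums and Gauss sums. The basic problem is then as follows.

\begin{question}
How large must two arbitrary sets $A,B$ of characters be to force cancellation in $\sum_{\chi\in A}\sum_{\psi\in B}\alpha_\chi\beta_\psi\,g(\chi\psi)$? In particular, does $|A|=|B|\approx q^{1/2}$ suffice?
\end{question}

Lu, Zheng and Zheng \cite{LZZ} established equidistribution when $|A||B|/(q\log^2q)\to\infty$. Xi \cite{Xi} combined H\"older's inequality with Katz's bounds for hypergeometric sums to treat $|A|>q^{1/2+\epsilon}$ and $|B|>q^\epsilon$, and both results were sharpened in \cite{LZ}.

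The same thresholds are familiar from the sums $\sum_{a\in A}\sum_{b\in B}\chi(a+b)$ over subsets of $\F_p$, where they go back to Vinogradov and Karatsuba (see \cite{FSX}). The Paley graph conjecture predicts a power saving in those sums for sets of size $p^\epsilon$, but to our knowledge none is known at size $p^{1/2}$. Cochrane \cite{Co} has recently shown that the trivial bound is not attained when both sets have at least $10p^{2/5}$ elements. For certain polynomial phases, such as $\e(ab+a^2b^2)$, the barrier was passed by Bourgain \cite{Bo}.

For Gauss sums, improvements of \eqref{eq:classical} were known for subgroups. If $A=B$ is the group of $k$ characters of order dividing $k$, then the norm of our bilinear form is
\[
\max_{a\ne0}\Bigl|\sum_{x\ne0}\e(ax^k)\Bigr|.
\]
Shparlinski \cite{Sh1} obtained a saving here for $k\approx p^{1/2}$, and much stronger results are due to Heath-Brown and Konyagin \cite{HK} and to Bourgain, Glibichuk and Konyagin \cite{BGK}. In this case the function
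\begin{equation}\label{eq:R}
R_A(x):=\sum_{\chi\in A}\chi(x)
\end{equation}
is supported on a small set, and it is enough to bound the number of solutions of equations in that set. For a general set $A$ the function $R_A$ is spread over the whole field, and counting solutions gains nothing. Our main task is to find cancellation in that situation.

\begin{remark}
Our argument does not apply to the powers $g(\chi\psi)^j$ with $j\ge2$. So we obtain cancellation, but not equidistribution of the arguments, for sets smaller than $q^{1/2}$. It also says nothing about the sums in the Paley graph conjecture.
\end{remark}

\subsection{Notation}

Implied constants in $\ll$ and $O(\cdot)$ are absolute unless a subscript indicates otherwise. In particular, they do not depend on $\e$. We write $\F=\F_q$ and $\F^\circ=\F\setminus\{0,1\}$. Every multiplicative character, including the trivial one, is taken to vanish at $0$ and at $\infty$. The norms $\|\cdot\|_r$ refer to counting measure, and $\|M\|$ is the operator norm of a matrix $M$.

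\section{Outline of the argument}

Suppose that $q=p$ is prime and $|A|=|B|=p^{1/2}$, and ignore logarithms and degenerate terms. Let $M$ be the matrix of the bilinear form. Since $\|M\|^4\le\tr((MM^*)^2)$, we would like to show that this trace is smaller than $p^4$ by a power of $p$.

We open the four Gauss sums in the trace and sum over the characters first. The resulting $R$ functions depend only on the ratios of four variables $x_i$, and averaging over a common dilation confines the $x_i$ to a hyperplane. The trace becomes roughly $pS$, where
\[
S=\sum_{s,t}R_A\Bigl(\frac st\Bigr)R_B\Bigl(\frac t{t-1}\Bigr)R_A\Bigl(\frac{t-1}{s-1}\Bigr)R_B\Bigl(\frac{s-1}s\Bigr).
\]
There are $p^2$ terms, and each factor has mean square $p^{1/2}$. Even if $R_A$ and $R_B$ had square-root cancellation everywhere, the triangle inequality would give only $S\ll p^3$, which is \eqref{eq:classical} again. We must find cancellation between the terms of $S$.

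We remove the third factor by Cauchy--Schwarz. This leaves a sum over $(s,t,s',t')$ subject to
\[
(s-1)(t'-1)=(t-1)(s'-1).
\]
The central step is to group these quadruples by the common value $\mu$ of the two products. Then $t'=\sigma_\mu(s)$ and $s'=\sigma_\mu(t)$ for a M\"obius involution $\sigma_\mu$, and for each $\mu$ we have a bilinear form in $s$ and $t$ with kernel
\[
K_\mu(s,t)=R_A\Bigl(\frac st\Bigr)R_A\Bigl(\frac{\sigma_\mu(s)}{\sigma_\mu(t)}\Bigr).
\]
We need to improve on $\|K_\mu\|\le p^{3/2}$. This matrix has two advantages over $M$. It is positive semidefinite, so its norm is controlled by its cubic trace. It also comes with an average over $\mu$, and up to dilations the maps $\sigma_\mu$ fill out almost all of $\PGL_2(\F_p)$. That group is $3$-transitive on the projective line, so the mean of the cubic trace can be computed exactly, whatever $A$ is. The mean is about $p^4$, and therefore $\|K_\mu\|\ll p^{4/3}$ on average. This saves a factor $p^{1/12}$ in $S$, provided that $R_B$ is never much larger than its typical size.

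The large values of $R_B$ lie in a sparse set, and for these we do use the triangle inequality. The level curves of the four arguments in $S$ form, in suitable coordinates, four pencils of lines. Incidence theorems show that few points can lie on a line from each of four sparse pencils. This is the only step in which subfields matter.

Three of these steps use known techniques. The dilation average in Lemma \ref{lem:trace} is a finite field form of the cancellation in \cite[Proposition 7.1]{GM}. Lemma \ref{lem:cubic} is a variant of the cubic trace bound \cite[Lemma 4.2]{GM}. The four pencils problem was studied by Chang and Solymosi \cite{CS}, and we reduce it to point-line incidences in the manner of Roche-Newton and Warren \cite{RW}.

\section{The matrix \texorpdfstring{$M$}{M} and its trace}

After replacing $B$ by its set of complex conjugates, our problem is to bound the norm of
\[
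M:=\bigl(g(\chi\overline\psi)\bigr)_{\chi\in A,\ \psi\in B}.
\]
In Sections 3 to 5 we assume that $q$ is larger than a suitable absolute constant and that
\begin{equation}\label{eq:standing}
1\le|B|\le|A|,\qquad q^{1/4}\le|A|\le\frac{q-1}2 .
\end{equation}
We write $\theta:=|A|/q$. For any set $C$ of characters, the function \eqref{eq:R} satisfies
\begin{equation}\label{eq:Rbasic}
|R_C(x)|\le|C|,\qquad R_C(1/x)=\overline{R_C(x)},\qquad\sum_{x\ne0}|R_C(x)|^2=(q-1)|C|.
\end{equation}

Let $\cZ$ be the set of all $z\in(\F^\circ)^4$ of the form
\begin{equation}\label{eq:Z}
z=\Bigl(\frac{x_1}{x_2},\frac{x_2}{x_3},\frac{x_3}{x_4},\frac{x_4}{x_1}\Bigr),\qquad x_i\in\F^\times,\quad x_1+x_3=x_2+x_4 .
\end{equation}
This set is invariant under cyclic permutation of the coordinates. For a function $f$ on $\F^\circ$ define
\[
S(f):=\sum_{z\in\cZ}R_A(z_1)R_B(z_2)R_A(z_3)f(z_4).
\]

\begin{lemma}[Expansion of the trace]\label{lem:trace}
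We have
\[
\|M\|^4\le q\,|S(R_B)|+2q^3|A||B|\theta .
\]
\end{lemma}

\begin{proof}
Opening the Gauss sums, we find that
\begin{align*}
\|M\|^4\le\tr((MM^*)^2)&=\sum_{\chi,\chi'\in A}\sum_{\psi,\psi'\in B}g(\chi\overline\psi)\,\overline{g(\chi\overline{\psi'})}\,g(\chi'\overline{\psi'})\,\overline{g(\chi'\overline\psi)}\\
&=\sum_{x\in(\F^\times)^4}\e(x_1-x_2+x_3-x_4)\Pi(x),
\end{align*}
where $\Pi(x):=R_A(x_1/x_2)R_B(x_2/x_3)R_A(x_3/x_4)R_B(x_4/x_1)$. Now $\Pi(ax)=\Pi(x)$ for $a\in\F^\times$, and $\sum_{a\ne0}\e(ay)$ equals $q-1$ if $y=0$ and $-1$ otherwise. Averaging over $a$ gives
\[
\tr((MM^*)^2)=\frac q{q-1}\sum_{x_1+x_3=x_2+x_4}\Pi(x)-\frac1{q-1}\sum_x\Pi(x).
\]
By orthogonality the last sum is $(q-1)^4|A\cap B|\ge0$, so it may be dropped.

In the first sum each tuple $z$ of ratios occurs $q-1$ times. If some $z_i$ equals $1$, then the linear equation forces either $z_1=z_3=1$ and $z_2z_4=1$, or $z_2=z_4=1$ and $z_1z_3=1$. By \eqref{eq:Rbasic} such tuples contribute at most $q^2(|A|^2|B|+|A||B|^2)$ to the trace. The remaining tuples contribute $qS(R_B)$.
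\end{proof}

Let $L\ge1$ be a parameter. Write $R_B=R_B^\flat+R_B^\sharp$, where $R_B^\flat$ is the restriction of $R_B$ to the set on which $|R_B|\le L|B|^{1/2}$. Then
\begin{equation}\label{eq:split}
S(R_B)=S_1+S_2,\qquad S_1:=S(R_B^\flat),\quad S_2:=S(R_B^\sharp).
\end{equation}

\section{The contribution of \texorpdfstring{$S_1$}{S1}: averaging over M\"obius maps}

In this section we prove the following estimate, which holds in every finite field.

\begin{proposition}[$S_1$ bound]\label{prop:S1}
We have
\[
S_1\ll q^2|A||B|\,\theta^{1/6}L^{1/3}.
\]
\end{proposition}

For $x,y$ in the projective line $\mathbb P^1(\F)$ and $\gamma\in\PGL_2(\F)$, put
\[
P(x,y):=\sum_{\chi\in A}\chi(x)\overline{\chi(y)},\qquad K_\gamma(x,y):=P(x,y)P(\gamma x,\gamma y).
\]
Thus $P(x,y)=R_A(x/y)$ if $x,y\in\F^\times$, and $P(x,y)=0$ otherwise. The matrix $K_\gamma$ is the sum over $\chi,\chi'\in A$ of the matrices $hh^*$ with $h(x)=\chi(x)\chi'(\gamma x)$, so it is positive semidefinite. For $\mu\in\F^\times$ let
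\[
\sigma_\mu(x):=1+\frac\mu{x-1}.
\]
This is an involution, and we abbreviate $K_{\sigma_\mu}$ to $K_\mu$.

\begin{lemma}[Mean value of the norms]\label{lem:mean}
We have
\[
\sum_{\mu\in\F^\times}\|K_\mu\|^3\ll q^3|A|^4 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:S1} assuming Lemma \ref{lem:mean}]
In \eqref{eq:Z} we have $x_1\ne x_4$, so we can normalize by $x_1-x_4=1$. Then $x=(s,t,t-1,s-1)$, and $\cZ$ is in bijection with the set of pairs of distinct elements $s,t\in\F^\circ$. Define functions on $\F^\circ$ by
\[
u(s):=R_B^\flat\Bigl(\frac{s-1}s\Bigr),\qquad v(t):=R_B\Bigl(\frac t{t-1}\Bigr),\qquad D(y):=\sum_{\substack{s,t\in\F^\circ\\ t-1=y(s-1)}}u(s)v(t)R_A\Bigl(\frac st\Bigr).
\]
We have $S_1=\sum_{y\in\F^\circ}R_A(y)D(y)$, and so Cauchy--Schwarz gives
\begin{equation}\label{eq:CS}
|S_1|^2\le q|A|\sum_{y\in\F^\circ}|D(y)|^2 .
\end{equation}
Expanding the square and using $\overline{R_A(s'/t')}=R_A(t'/s')$, we get
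\[
\sum_{y\in\F^\circ}|D(y)|^2=\sum_{\substack{s,t,s',t'\in\F^\circ,\ s\ne t\\(s-1)(t'-1)=(t-1)(s'-1)}}u(s)v(t)\overline{u(s')v(t')}\,R_A\Bigl(\frac st\Bigr)R_A\Bigl(\frac{t'}{s'}\Bigr).
\]

Let $\mu\in\F^\times$ be the common value of the two products, so that $t'=\sigma_\mu(s)$ and $s'=\sigma_\mu(t)$. All four variables lie in $\F^\circ$ precisely when $s$ and $t$ lie in $\Omega_\mu:=\F\setminus\{0,1,1-\mu\}$, a set which is preserved by $\sigma_\mu$. Hence
\begin{equation}\label{eq:regroup}
\sum_{y\in\F^\circ}|D(y)|^2=\sum_{\mu\in\F^\times}\ \sum_{\substack{s,t\in\Omega_\mu\\ s\ne t}}a_\mu(s)K_\mu(s,t)b_\mu(t),
\end{equation}
where $a_\mu(s):=u(s)\overline{v(\sigma_\mu(s))}$ and $b_\mu(t):=v(t)\overline{u(\sigma_\mu(t))}$. Since $\sigma_\mu$ is an involution, both $\|a_\mu\|_2^2$ and $\|b_\mu\|_2^2$ are equal to
\begin{equation}\label{eq:w}
w(\mu):=\sum_{\substack{s,t\in\F^\circ\\(s-1)(t-1)=\mu}}|u(s)|^2|v(t)|^2 .
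\end{equation}

On $\Omega_\mu$ the diagonal entries of $K_\mu$ all equal $|A|^2$, and in particular $|A|^2\le\|K_\mu\|$. Deleting the diagonal therefore leaves a Hermitian matrix with eigenvalues in $[-|A|^2,\|K_\mu\|]$, whose norm is at most $\|K_\mu\|$. So the inner sum in \eqref{eq:regroup} has absolute value at most $\|K_\mu\|w(\mu)$. By \eqref{eq:CS}, H\"older's inequality and Lemma \ref{lem:mean},
\begin{equation}\label{eq:S1w}
|S_1|^2\ll q^2|A|^{7/3}\|w\|_{3/2}.
\end{equation}

Finally, $\|u\|_2^2$ and $\|v\|_2^2$ are at most $q|B|$, and $\|u\|_\infty^2\le L^2|B|$. Therefore
\begin{equation}\label{eq:w1}
\|w\|_1\le q^2|B|^2,\qquad\|w\|_\infty\le L^2q|B|^2,
\end{equation}
and so $\|w\|_{3/2}\le\|w\|_1^{2/3}\|w\|_\infty^{1/3}\le L^{2/3}q^{5/3}|B|^2$. Thus \eqref{eq:S1w} gives $S_1\ll q^{11/6}|A|^{7/6}|B|L^{1/3}$, as claimed.
\end{proof}

It remains to prove Lemma \ref{lem:mean}. When $|A|$ is not close to $q^{1/2}$, the trace of $K_\gamma^3$ comes mostly from a large number of small eigenvalues. The next lemma lets us discard them.

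\begin{lemma}[Norms from cubic traces]\label{lem:cubic}
If $K$ is a positive semidefinite matrix and $\lambda\ge0$, then
\[
\|K\|^3\le8\lambda^3+4\bigl(\tr K^3-2\lambda\tr K^2+\lambda^2\tr K\bigr).
\]
\end{lemma}

\begin{proof}
The expression in parentheses is the sum of $\nu(\nu-\lambda)^2$ over the eigenvalues $\nu$ of $K$, and every term is non-negative. The largest eigenvalue $\nu$ satisfies either $\nu\le2\lambda$ or $\nu^3\le4\nu(\nu-\lambda)^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mean}]
Write $k=|A|$ and $n=q-1$. We have $P^2=nP$ by orthogonality, and $P(x,x)=k$ for $x\in\F^\times$. Thus $\tr P^j=n^jk$. With $\sum^*$ denoting a sum over distinct points of $\mathbb P^1(\F)$, it follows that
\begin{align*}
\sum_xP(x,x)^j&=nk^j,\\
\sideset{}{^*}\sum_{x,y}P(x,y)P(y,x)&=nk(n-k),\\
\sideset{}{^*}\sum_{x,y}P(x,x)P(x,y)P(y,x)&=nk^2(n-k),\\
\sideset{}{^*}\sum_{x,y,z}P(x,y)P(y,z)P(z,x)&=n^3k-nk^3-3nk^2(n-k)=nk(n-k)(n-2k).
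\end{align*}

Let $\E$ denote the average over $\gamma\in\PGL_2(\F)$. For $j\le3$, a uniformly chosen $\gamma$ sends a given $j$-tuple of distinct points to a uniformly chosen $j$-tuple of distinct points. The numbers of such tuples are $q+1$, $(q+1)q$ and $(q+1)qn$. We expand $\tr K_\gamma^j$ and sort the terms according to which indices coincide. Each pattern then contributes, on average, the square of one of the sums above divided by the corresponding number of tuples. Setting $c:=n^2k^2/(q+1)$ and $\rho:=(n-k)^2/q$, we obtain
\begin{align*}
\E\tr K_\gamma&=c,\\
\E\tr K_\gamma^2&=c\,(k^2+\rho),\\
\E\tr K_\gamma^3&=c\Bigl(k^4+3k^2\rho+\rho\,\frac{(n-2k)^2}n\Bigr).
\end{align*}
Lemma \ref{lem:cubic} with $\lambda=k^2+\rho$ now gives
\[
\E\|K_\gamma\|^3\le8(k^2+\rho)^3+4c\rho\Bigl(k^2+\frac{(n-2k)^2}n-\rho\Bigr).
\]
Since $k\le n/2$, we have $(n-2k)^2/n-\rho\le(n-k)^2(1/n-1/q)\le1$. Also $c\le qk^2$ and $\rho\le q$. Using $q^{1/4}\le k\le q$, we conclude that
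\begin{equation}\label{eq:meanG}
\E\|K_\gamma\|^3\ll k^6+q^3+q^2k^4\ll q^2k^4 .
\end{equation}

Now consider the maps $\gamma(x)=a\,\sigma_\mu(bx)$ with $a,b,\mu\in\F^\times$. These are all distinct, because $\gamma(\infty)=a$ and the pole of $\gamma$ is $1/b$. Since $P(ax,ay)=P(x,y)$, we have $K_\gamma(x,y)=K_\mu(bx,by)$, and hence $\|K_\gamma\|=\|K_\mu\|$. Therefore
\[
n^2\sum_{\mu\in\F^\times}\|K_\mu\|^3\le(q+1)qn\ \E\|K_\gamma\|^3,
\]
and the lemma follows from \eqref{eq:meanG}.
\end{proof}

\section{The contribution of \texorpdfstring{$S_2$}{S2}: four pencils of lines}

We now treat the large values of $R_B$.

\begin{proposition}[$S_2$ bound]\label{prop:S2}
If $q$ is prime, then
\[
S_2\ll q^2|A||B|\bigl(L^{-1}+\theta^{1/8}\bigr)(\log q)^4 .
\]
If $q$ is not a square and $|A|\le q^{0.501}$, then
\[
S_2\ll q^2|A||B|\bigl(L^{-1}+q^{-1/2200}\bigr)(\log q)^4 .
\]
\end{proposition}

Write $I(U\times V,\cL)$ for the number of incidences between $U\times V\subseteq\F^2$ and a set of lines $\cL$. For an integer $1\le Y\le q-2$, let $\iota(Y)$ be the maximum of
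\begin{equation}\label{eq:iota}
\frac{I(U\times V,\cL)}{Y|U||V|}
\end{equation}
over all $U,V\subseteq\F$ with $|U|,|V|\ge Y$ and all sets $\cL$ of $Y^2$ lines, none of which is parallel to an axis.

\begin{lemma}[Points of $\cZ$ in a box]\label{lem:pencils}
Let $X_1,\dots,X_4$ be non-empty subsets of $\F^\circ$, and let $Y=\min_i|X_i|$. Then
\[
|\cZ\cap(X_1\times X_2\times X_3\times X_4)|^2\le\iota(Y)\,|X_1||X_2||X_3||X_4| .
\]
\end{lemma}

\begin{lemma}[Normalized incidence bounds]\label{lem:iota}
If $q$ is prime, then $\iota(Y)\ll Y/q+Y^{-1/4}$. If $q$ is not a square and $Y\ge q^{0.49}$, then $\iota(Y)\ll Y/q+q^{-1/1100}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:S2} assuming Lemmas \ref{lem:pencils} and \ref{lem:iota}]
Let $C$ be $A$ or $B$. Partition $\F^\circ$ according to the least $H\in\{1,2,4,\dots\}$ for which $|R_C(x)|\le H|C|^{1/2}$. By \eqref{eq:Rbasic}, only values $H<2|C|^{1/2}$ occur, and the part corresponding to $H$ has at most $4q/H^2$ elements. Enlarge that part to a set $X_C(H)\subseteq\F^\circ$ with exactly $\min(q-2,\lfloor4q/H^2\rfloor)$ elements. Then
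\[
\frac1{2\theta}\le|X_C(H)|\le\frac{4q}{H^2}.
\]
The support of $R_B^\sharp$ meets only parts with $H>L$. By the triangle inequality,
\[
|S_2|\le|A||B|\sum_{\substack{H_1,\dots,H_4\\H_4>L}}H_1H_2H_3H_4\,\bigl|\cZ\cap\bigl(X_A(H_1)\times X_B(H_2)\times X_A(H_3)\times X_B(H_4)\bigr)\bigr|.
\]
There are $O((\log q)^4)$ terms, and in each of them the smallest of the four sets has size between $1/(2\theta)$ and $4q/L^2$. Lemma \ref{lem:pencils} therefore gives
\begin{equation}\label{eq:S2iota}
S_2\ll q^2|A||B|(\log q)^4\max_{1/(2\theta)\le Y\le4q/L^2}\iota(Y)^{1/2},
\end{equation}
where an empty maximum is zero. Both claims now follow from Lemma \ref{lem:iota}. For the second, note that $1/(2\theta)\ge q^{0.499}/2\ge q^{0.49}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pencils}]
By cyclic symmetry we may assume that $|X_2|=Y$. Dividing the linear equation in \eqref{eq:Z} by $x_3$ and by $x_2$, we see that every $z\in\cZ$ satisfies
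\begin{equation}\label{eq:relations}
z_2(z_1-1)=\frac1{z_3}-1,\qquad z_1(z_4-1)=\frac1{z_2}-1 .
\end{equation}
In particular, $z$ is determined by $z_1$ and $z_2$.

Let $\cN$ be the number of points of $\cZ$ in the box. By Cauchy--Schwarz, there are at least $\cN^2/|X_1|$ ordered pairs $(z,z')$ of such points with $z_1=z_1'$. For such a pair put $\xi=1/z_3-1$ and $\zeta=1/(z_4'-1)$. By \eqref{eq:relations}, both $1+\xi/z_2$ and $(1/z_2'-1)\zeta$ are equal to $z_1$, and so
\begin{equation}\label{eq:line}
\Bigl(\frac1{z_2'}-1\Bigr)\zeta-\frac\xi{z_2}=1 .
\end{equation}
As $(z_2,z_2')$ runs over $X_2^2$, equation \eqref{eq:line} describes a set $\cL$ of $Y^2$ distinct lines, none parallel to an axis. The point $(\xi,\zeta)$ lies in $U\times V$, where
\[
U=\{1/x-1:x\in X_3\},\qquad V=\{1/(x-1):x\in X_4\}.
\]
The line and the point together determine $z_2$, $z_2'$ and $z_1$, and hence the pair $(z,z')$. Thus
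\[
\frac{\cN^2}{|X_1|}\le I(U\times V,\cL)\le\iota(Y)\,|X_2||X_3||X_4|.\qedhere
\]
\end{proof}

For Lemma \ref{lem:iota} we quote three results.

\begin{theorem}[Incidence bounds]\label{thm:incidence}
Let $U,V\subseteq\F_q$ with $|U|\le|V|$, let $\cL$ be a set of lines in $\F_q^2$, and let $I=I(U\times V,\cL)$.
\begin{enumerate}
\item[(a)] \textup{(Vinh \cite[Theorem 3]{V})} We have
\[
I\le q^{-1}|U||V||\cL|+(q|U||V||\cL|)^{1/2}.
\]
\item[(b)] \textup{(Stevens and de Zeeuw \cite[Theorem 4]{SZ})} There is an absolute constant $c_0>0$ such that if $q$ is prime, $|U||V|^2\le|\cL|^3$ and $|U||\cL|\le c_0q^2$, then
\[
I\ll|U|^{3/4}|V|^{1/2}|\cL|^{3/4}+|\cL|.
\]
\item[(c)] \textup{(Mohammadi \cite[Theorem 2]{Mo})} Suppose that $U=V=Z$, and that $|Z\cap(aE+b)|\le\max(|E|^{1/2},|Z|^{51/52})$ for every proper subfield $E$ and all $a,b\in\F_q$. Then
\[
I\ll\bigl(|Z|^{173/104}+q^{-1/285}|Z|^{476/285}\bigr)|\cL|^{2/3}+|\cL|.
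\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:iota}]
Choose $U,V,\cL$ attaining the maximum in \eqref{eq:iota}. After exchanging the coordinates if necessary, $Y\le|U|\le|V|$. Each line contains at most $|U|$ of the points. This observation and Theorem \ref{thm:incidence}(a) give
\begin{equation}\label{eq:easy}
\iota(Y)\le\frac Y{|V|},\qquad\iota(Y)\le\frac Yq+\frac{q^{1/2}}{|U|}.
\end{equation}

First let $q$ be prime. If $|U||V|^2>Y^6$, then $|V|>Y^2$, and so $\iota(Y)\le1/Y$. If $|U|Y^2>c_0q^2$, then $q\ll|U|^{3/2}$, and the second bound in \eqref{eq:easy} is $O(Y/q+Y^{-1/4})$. In the remaining case Theorem \ref{thm:incidence}(b) applies, and
\[
\iota(Y)\ll\frac{Y^{1/2}}{|U|^{1/4}|V|^{1/2}}+\frac Y{|U||V|}\ll Y^{-1/4}.
\]

Now suppose that $q$ is not a square and $Y\ge q^{0.49}$, and put $\eta=1/1100$. By \eqref{eq:easy} we may assume that $|V|\le q^\eta Y$ and $Y\le q^{1/2+\eta}$. The set $Z=U\cup V$ then satisfies $q^{0.49}\le|Z|\le2|V|\le2q^{0.51}$. Since $q$ is not a square, every proper subfield has at most $q^{1/3}\le|Z|^{51/52}$ elements, so Theorem \ref{thm:incidence}(c) applies to $Z$. The factor in parentheses there is
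\[
|Z|^{5/3}\bigl(|Z|^{-1/312}+(|Z|/q)^{1/285}\bigr)\ll|V|^{5/3}q^{-1/640}.
\]
Since $5\eta/3<1/640$, we find that
\[
\iota(Y)\ll\frac{Y^{1/3}|V|^{2/3}}{|U|}\,q^{-1/640}+\frac1Y\ll q^{2\eta/3-1/640}\le q^{-\eta}.\qedhere
\]
\end{proof}

\section{Proof of the bounds for bilinear forms}

We now put together the estimates for $S_1$ and $S_2$. Throughout we may assume that $q$ is large, since otherwise \eqref{eq:classical} suffices.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $|A|>(p-1)/2$, the result follows from the first bound in \eqref{eq:classical}. If $|A|<p^{1/4}$, then $|A|^7|B|^8\le p^7$ and it follows from the second. So we may assume \eqref{eq:standing}. By Lemma \ref{lem:trace}, \eqref{eq:split} and Propositions \ref{prop:S1} and \ref{prop:S2},
\[
\|M\|^4\ll p^3|A||B|\bigl(\theta^{1/6}L^{1/3}+L^{-1}+\theta^{1/8}\bigr)(\log p)^4 .
\]
The three terms are equal when $L=\theta^{-1/8}$. With this choice,
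\[
\|M\|^4\ll p^{23/8}|A|^{9/8}|B|(\log p)^4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose that $q$ is not a square. By symmetry we may take $|B|\le|A|$, and by enlarging $A$ we may take $|A|\ge q^{1/4}$. Then \eqref{eq:standing} holds, and $\theta\le q^{-0.499}$. We again choose $L=\theta^{-1/8}$, but use the second bound of Proposition \ref{prop:S2}. Since $6\delta<1/2200$, this gives
\[
\|M\|^4\ll q^{3-1/2200}|A||B|(\log q)^4\le q^{4+2\delta-1/2200}(\log q)^4\ll q^{4-4\delta}.
\]

The example for $q=r^2$ is the classical evaluation of Stickelberger. Let $A=B$ be the group of $r+1$ characters which are trivial on $\F_r^\times$. The elements $x$ for which $\e$ is trivial on $x\F_r$ form a line $x_0\F_r$. Summing over each coset of $\F_r^\times$, we see that
\begin{equation}\label{eq:stick}
g(\chi)=r\chi(x_0)\qquad\text{for non-trivial }\chi\in A,
\end{equation}
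while the trivial character has Gauss sum $-1$. If $\alpha_\chi=\beta_\chi=\overline{\chi(x_0)}$, the bilinear form therefore equals $(r+1)(r^2-1)=(q-1)\|\alpha\|_2\|\beta\|_2$.
\end{proof}

When $|B|<p^{1/2}$, the bound for $\|w\|_\infty$ in \eqref{eq:w1} is wasteful. To profit from this we also need a better bound for $S_2$, which is supplied by a recent preprint of Lewko \cite[Theorem 1]{Le} (see also Miao and Xie \cite{MX}). It states that the number of incidences between $m$ points and $\ell$ lines in $\F_p^2$ is at most
\begin{equation}\label{eq:lewko}
3(m\ell)^{2/3}+m+\ell+\frac{m\ell}p .
\end{equation}
We use this only in the next proposition.

\begin{proposition}[Refinement for small sets]\label{prop:refined}
In the setting of Theorem \ref{thm:main}, suppose also that $|B|\le p^{1/2}$. Then the factor $p^{23/32}|A|^{9/32}|B|^{1/4}$ can be replaced by
\[
p^{17/24}|A|^{7/24}|B|^{1/4}+p^{11/16}|A|^{9/32}|B|^{5/16}.
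\]
This saves a power of $p$ over \eqref{eq:classical} when $p^{6/13+\epsilon}\le|A|=|B|\le p^{1/2}$.
\end{proposition}

\begin{proof}
If \eqref{eq:standing} fails, then the bound \eqref{eq:classical} is at most a constant times the first term, so we may assume \eqref{eq:standing}. Applying \eqref{eq:lewko} with $m=|U||V|$ and $\ell=Y^2$ gives $\iota(Y)\ll Y/p+Y^{-1/3}$. By \eqref{eq:S2iota},
\[
S_2\ll p^2|A||B|\bigl(L^{-1}+\theta^{1/6}\bigr)(\log p)^4 .
\]

The function $w$ in \eqref{eq:w} is the convolution on $\F_p^\times$ of $F_1(x)=|u(1+x)|^2$, where $u(0):=0$, with
\[
F_2(y)=|R_B(1+1/y)|^2=\sum_{\psi,\psi'\in B}(\psi\overline{\psi'})(1+1/y).
\]
We have $\|F_1\|_1\le p|B|$ and $\|F_1\|_2\le Lp^{1/2}|B|$. The terms of $F_2$ with $\psi=\psi'$ add up to a function bounded by $|B|$. For a non-trivial character $\omega$ and any character $\chi$, the sum
\[
\sum_{y\ne0}\omega(1+1/y)\chi(y)=\chi(-1)J(\overline\chi,\omega)
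\]
has modulus at most $p^{1/2}$. So convolution with the remaining terms of $F_2$ is an operator of norm at most $p^{1/2}|B|^2$. Writing $\kappa=|B|^2/p\le1$, we get
\[
\|w\|_2\le p^{1/2}|B|\,\|F_1\|_1+p^{1/2}|B|^2\|F_1\|_2\le p^{3/2}|B|^2(1+L\kappa^{1/2}).
\]
Since $\|w\|_{3/2}\le\|w\|_1^{1/3}\|w\|_2^{2/3}$, it follows from \eqref{eq:S1w} and \eqref{eq:w1} that
\[
S_1\ll p^2|A||B|\,\theta^{1/6}(1+L\kappa^{1/2})^{1/3}.
\]
We choose $L=(\theta\kappa)^{-1/8}$. Lemma \ref{lem:trace} then gives
\[
\|M\|^4\ll p^3|A||B|\bigl(\theta^{1/6}+(\theta\kappa)^{1/8}\bigr)(\log p)^4,
\]
and we take fourth roots.
\end{proof}

\section{Applications to Jacobi sums, intervals and difference sets}

\subsection{Proof of Corollary \ref{cor:cancel}}

Let $k=\lceil p^{7/15+\epsilon}\rceil$, and partition $A$ and $B$ into blocks of size between $k$ and $2k$. There are at most $|A||B|/k^2$ pairs of blocks. By Theorem \ref{thm:main}, each pair contributes $O(p^{23/32}k^{49/32}\log p)$ to the sum with Gauss sums. The total is
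\[
\ll p^{23/32}k^{-15/32}(\log p)|A||B|\le p^{1/2-15\epsilon/32}(\log p)|A||B|,
\]
which is acceptable. By \eqref{eq:JG}, the complex conjugate of the sum with Jacobi sums has the same form, with the coefficients $\overline{\alpha_\chi g(\chi)}/p^{1/2}$ and $\overline{\beta_\psi g(\psi)}/p^{1/2}$. These again have modulus at most $1$. \qed

\subsection{Proof of Corollaries \ref{cor:interval} and \ref{cor:singer}}

Put $F(x)=\sum_{\chi\in A}\alpha_\chi\chi(x)$. Then $\sum_x|F(x)|^2=(q-1)\|\alpha\|_2^2$, and for every non-trivial additive character $\e$ we have
\begin{equation}\label{eq:twist}
\sum_x\e(x)|F(x)|^2=\sum_{\chi,\psi\in A}\alpha_\chi\overline{\alpha_\psi}\,g(\chi\overline\psi).
\end{equation}

For Corollary \ref{cor:interval}, expand the indicator function of $I$ as $\sum_{h\in\F_p}c_he^{2\pi ihx/p}$. Here $c_0=N/p$ and $\sum_h|c_h|\ll\log p$. The term $h=0$ contributes $(N+O(1))\|\alpha\|_2^2$. For $h\ne0$ we bound \eqref{eq:twist} by Theorem \ref{thm:main}, and summing over $h$ gives the stated error term.

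For Corollary \ref{cor:singer}, take $\e(x)=e^{2\pi i\Tr(x)/p}$. The function $F$ is constant on the cosets of $\F_p^\times$. The sum of $\e$ over such a coset is $p-1$ if the coset belongs to $\cD$, and $-1$ otherwise. Hence \eqref{eq:twist} becomes
\begin{equation}\label{eq:singer}
p\sum_{x\in\cD}|F(x)|^2=|\Gamma|\,\|\alpha\|_2^2+\sum_{\chi,\psi\in A}\alpha_\chi\overline{\alpha_\psi}\,g(\chi\overline\psi).
\end{equation}
We have $|\cD|=(p^{d-1}-1)/(p-1)$, so $|\Gamma|=p|\cD|+1$ and $p|\cD|\ge q/p$. If $d$ is odd, then $q$ is not a square. Dividing \eqref{eq:singer} by $p|\cD|$ and applying Theorem \ref{thm:general}, we find that the mean of $|F|^2$ over $\cD$ is $(1+O(pq^{-\delta}))\|\alpha\|_2^2$. This proves the first claim, since $p=q^{1/d}\le q^{\delta/2}$.

If $d$ is even, take $A$ as in \eqref{eq:stick} and $\alpha_\chi=\overline{\chi(x_0)}$. These characters are trivial on $\F_p^\times$, and the last sum in \eqref{eq:singer} equals $(q-1)\|\alpha\|_2^2=(p-1)|\Gamma|\,\|\alpha\|_2^2$. The mean of $|F|^2$ over $\cD$ is then $|\Gamma|\,\|\alpha\|_2^2/|\cD|$, which exceeds $p\|\alpha\|_2^2$. \qed

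\end{document}
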